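\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hhyp}{h_{\mathrm{hyp}}}

\begin{document}

\title[Barcode entropy of almost all geodesic flows]{Barcode entropy equals topological entropy\\ for almost all geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a closed manifold of any dimension, the barcode entropy of the geodesic flow equals its topological entropy for all Riemannian metrics outside a set of infinite codimension. More precisely, if a finite-dimensional family of metrics is multiplied by one random smooth conformal factor, then almost surely the topological entropy of every member is the supremum of the entropies of its horseshoes. Such metrics are $C^\infty$-generic, both entropies are continuous at them, and their hyperbolic closed geodesics grow at least at the rate of the topological entropy. The main tool is a way to remove zero Lyapunov exponents without changing the metric.
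\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that the Morse theory of the energy functional determines the topological entropy of the geodesic flow, in every dimension, for all Riemannian metrics but a set of infinite codimension. The invariant that does this is the \emph{barcode entropy} $\hbar$ of Ginzburg, G\"urel and Mazzucchelli \cite{GGM}, the exponential rate at which bars of non-negligible length appear in the barcode of the free loop space. They proved that
\[
\hhyp\le\hbar\le\htop,
\]
where $\hhyp$ is the supremum of the entropies of horseshoes. On surfaces the outer terms agree, by Katok's theorem \cite{Kat} in its version for flows \cite{LY}, and hence $\hbar=\htop$. The theory for Hamiltonian diffeomorphisms \cite{CGG} and for Reeb flows has the same shape, with an equality in the lowest dimension only; see the survey \cite{CGGM}.

In higher dimensions, a measure of positive entropy may have zero Lyapunov exponents transversally to the flow, and the identity $\hhyp=\htop$ fails. The product of a hyperbolic surface and a circle has positive entropy and no horseshoe, and \c{C}ineli \cite{Cin} constructed Hamiltonian diffeomorphisms with $\hbar=0<\htop$. Our main result, Theorem~\ref{A}, says that for geodesic flows such behavior is infinitely degenerate. In almost every family of metrics with finitely many parameters, \emph{every} member satisfies
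\[
\hhyp=\hbar=\htop.
\]
In particular, this holds for a $C^\infty$-generic metric in each conformal class (Corollary~\ref{B}), and the closed geodesics of these metrics grow with exponent at least $\htop$ (Corollary~\ref{C}).

The usual way to produce closed orbits in a generic system is a closing lemma. For geodesic flows in dimension three or more, such a lemma is, to our knowledge, available only in the $C^1$-topology on metrics \cite{Rif}, which is too weak to control the entropy. The recent smooth closing lemma \cite{Clo} concerns surfaces. Contreras \cite{Con} proved that a horseshoe exists for a $C^2$-open and dense set of metrics, but without comparing its entropy to $\htop$. The estimates of Gromov \cite{Gro78} and Ballmann--Ziller \cite{BZ} count the closed geodesics of bumpy metrics in terms of loop space homology. By \cite{GHLL}, they give exponential growth on all rationally hyperbolic manifolds, at a rate governed by the homology. Our results involve no topological assumption and recover the full entropy.

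The proof of Theorem~\ref{A} uses no closing lemma. It rests on Theorem~\ref{D}, which replaces a measure of large entropy by another measure of the \emph{same} flow having fewer zero exponents. Positive entropy provides exponentially many orbit segments with nearly the same ends. We show that a random conformal factor spreads their displacements in the neutral directions smoothly, down to an exponentially small scale. A small neutral error can then be cancelled by exchanging one segment for another. Doing this at a sequence of scales, we concatenate returns to a Pesin set, as Katok does in the hyperbolic case. We apply the construction to pairs formed by a geodesic and a Jacobi field, and rescale the Jacobi field slightly at each return. This creates a new non-zero exponent.

Two difficulties are specific to geodesic flows. First, a change of metric is not local in phase space. We overcome this by showing that, in all but exponentially few pairs of long geodesics, one of the two passes exactly once through a small ball that the other misses. Second, without curvature assumptions one cannot control the whole linearized flow to first order; cf.~\cite{KT,Con}. One can always control a single Jacobi field, and for this reason we remove the zero exponents one pair at a time.

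Several of the ingredients have well-known ancestors. Steering a central coordinate by the choice of an itinerary is the principle of blenders \cite{BD}, and control at a sequence of scales appears in \cite{BBD}. Our Fourier estimate is in the spirit of Kaufman \cite{Kau}. Random perturbations with many parameters were used to obtain covering and transversality properties by Moreira--Yoccoz \cite{MY} and Tsujii \cite{Tsu}.

\section{Main results}

\subsection{Three entropies}

Throughout, $M$ is a closed connected manifold of dimension at least two, metrics are of class $C^\infty$, spaces of metrics carry the $C^\infty$-topology, and logarithms are natural. We write $\log^+=\max\{0,\log\}$.

Let $g$ be a metric on $M$, let $\mathcal E$ be its energy functional on the free loop space, and let $\F$ be a field. The homology groups of the sets $\{\mathcal E<c^2\}$ relative to the constant loops, with coefficients in $\F$, form a persistence module. Let $b_{\epsilon,c}$ be the number of its bars that have length at least $\epsilon$ and meet $(0,c]$. The barcode entropy is
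\[
\hbar(g;\F)=\lim_{\epsilon\to0^+}\limsup_{c\to\infty}\frac{\log^+b_{\epsilon,c}}{c}.
\]
We write $\htop(g)$ for the topological entropy of the geodesic flow. By a \emph{horseshoe} we mean a locally maximal hyperbolic compact invariant set of positive entropy, and $\hhyp(g)$ is the supremum of the entropies of the horseshoes, or zero if there are none. By \cite[Theorems A and B]{GGM} and Yomdin's theorem,
\begin{equation}\label{e:GGM}
\hhyp(g)\le\hbar(g;\F)\le\htop(g).
\end{equation}
We denote by $\HH$ the set of metrics with $\hhyp(g)=\htop(g)$.

\subsection{Typical metrics}

\begin{maintheorem}\label{A}
There is a centered Gaussian probability measure $\PP$ on $C^\infty(M)$ with the following property. Let $(g_\omega)_{\omega\in[0,1]^k}$, $k\ge0$, be any smooth family of metrics. Then, for $\PP$-almost every $u$, all the metrics $g=e^{2u}g_\omega$, $\omega\in[0,1]^k$, satisfy
\[
\hhyp(g)=\hbar(g;\F)=\htop(g)\qquad\text{for every field }\F.
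\]
\end{maintheorem}

For $k=0$, this says that $\HH$ is prevalent \cite{HSY} in each conformal class. The statement for all $k$ is what we mean by saying that the complement of $\HH$ has infinite codimension. It has a Baire counterpart.

\begin{maincor}\label{B}
For each $k\ge0$, the families contained in $\HH$ form a dense $G_\delta$ set in the space of smooth $k$-parameter families of metrics. The set $\HH$ itself is a dense $G_\delta$ set in the space of metrics and in each conformal class. The functions $\htop$ and $\hbar(\,\cdot\,;\F)$ are continuous at every point of $\HH$.
\end{maincor}

Let $\mathcal N_g(T)$ be the number of geometrically distinct hyperbolic closed geodesics of length at most $T$.

\begin{maincor}\label{C}
Every $g\in\HH$ satisfies
\[
\liminf_{T\to\infty}\frac{\log^+\mathcal N_g(T)}{T}\ge\htop(g).
\]
If $\pi_1(M)$ has exponential growth, or if $M$ is simply connected and rationally hyperbolic, then the metrics with a horseshoe form an open and dense set, and $\mathcal N_g$ grows exponentially for each of them.
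\end{maincor}

\begin{rem}
Corollary~\ref{C} makes no assumption on the number of conjugacy classes of $\pi_1(M)$. The product example in the introduction shows that $\HH$ need not contain all metrics. We do not decide here whether $\hbar=\htop$ outside $\HH$.
\end{rem}

\subsection{Removing zero Lyapunov exponents}

Let $\mu$ be an ergodic measure of the time-one map of the geodesic flow. We denote its entropy by $h_\mu$, and the number of its positive Lyapunov exponents, with multiplicity, by $d_+(\mu)$. We have $d_+(\mu)\le\dim M-1$, with equality exactly when the flow direction carries the only zero exponent.

\begin{maintheorem}\label{D}
There is a centered Gaussian probability measure $\PP$ on $C^\infty(M)$ such that, for every smooth family $(g_\omega)_{\omega\in[0,1]^k}$ and $\PP$-almost every $u$, all the metrics $g=e^{2u}g_\omega$ have the following property. Let $\mu$ be an ergodic measure of the time-one map with
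\[
h_\mu>\tfrac9{10}\htop(g),\qquad d_+(\mu)<\dim M-1.
\]
Then for every $\delta>0$ this map has an ergodic measure $\nu$ with $h_\nu>h_\mu-\delta$ and $d_+(\nu)>d_+(\mu)$.
\end{maintheorem}

\subsection{Organization of the paper}

Section~\ref{s:prelim} contains preliminary lemmas and the definition of $\PP$. In Section~\ref{s:equality} we deduce Theorem~\ref{A} and its corollaries from Theorem~\ref{D}. Section~\ref{s:blocks} describes the transport of unstable discs along orbit segments. In Section~\ref{s:steering} we show that the central position of such a disc can be corrected (Proposition~\ref{p:steering}). Theorem~\ref{D} is proved in Section~\ref{s:exponent}.

\section{Jacobi fields and conformal perturbations}\label{s:prelim}

\subsection{The extended phase space}

Let $X$ be the unit cotangent bundle of an auxiliary metric, viewed as the space of rays in $T^*M$, and let $\xi\subset TX$ be its contact distribution. The geodesic flow of any metric $g$ may be regarded as a flow $\phi_t$ on $X$. It is reversed by the isometry $x\mapsto-x$, and $d\phi_t$ preserves $\xi$ and a symplectic form on it. The vectors of $\xi$ correspond to normal Jacobi fields.

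Let $Y$ be the complement of the zero section in $\xi$, and let $Z$ be the unit sphere bundle of $\xi$. Thus $Y=Z\times\R$, the second coordinate being $r(y)=\log|y|$. The diffeomorphism $f=f_g=d\phi_1$ of $Y$ commutes with the translations $\tau_s$ in $r$, and induces a diffeomorphism $\bar f$ of $Z$.

We embed $Z$ in some $\R^{d-1}$, so that $Y\subset\R^d$, and use the Euclidean norm. Let $F=F_g$ be the nearest-point projection onto $Y$ followed by $f$. This map is defined on a uniform neighborhood of $Y$, commutes with $\tau_s$, and has bounded derivatives. For $y\in Y$, the matrix $DF(y)$ vanishes on the normal space and has image $T_{f(y)}Y$.

\begin{lem}\label{l:exponents}
Let $\hat\nu$ be an ergodic measure of $\bar f$ projecting to a measure $\nu$ on $X$, and let $\lambda_i$ be the exponents of $\nu$ on $\xi$. Then $\chi=\lim\frac1t(r(f^ty)-r(y))$ is one of the $\lambda_i$, and the exponents of $Df$ on $TY$ are $0$, the $\lambda_i$, and the $\lambda_i-\chi$.
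\end{lem}

\begin{proof}
The first claim is part of the Oseledets theorem. The kernel of $T_yY\to T_xX$ is invariant, and it is a copy of $\xi_x$ with a norm equivalent to $|\cdot|/|y|$. Its exponents are therefore the $\lambda_i-\chi$. The quotient $TX$ accounts for the others.
\end{proof}

\subsection{Counting orbits}

Two orbit segments of the same length are \emph{$\sigma$-separated} if they are more than $\sigma$ apart at some time.

\begin{lem}\label{l:count}
For each metric $g$ and $\kappa>0$, there are $\epsilon_1,C>0$ such that the following holds for all metrics in a neighborhood of $g$, all $n\ge1$ and all $\sigma\in(0,1)$.
\begin{enumerate}
\item[(i)] $X$ is covered by at most $Ce^{(\htop(g)+\kappa)n}$ sets whose images under $\phi_t$, $0\le t\le n$, have diameter at most $\epsilon_1$.
\item[(ii)] A $\sigma$-separated family of $\bar f$-orbits of length $n$, whose projections to $X$ stay within $2\epsilon_1$ of one another, has at most $Ce^{\kappa n}\sigma^{-d}$ members.
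\end{enumerate}
\end{lem}

\begin{proof}
We use Yomdin's reparametrization theorem in the following form \cite{Yom,Gro87,Buz}. There are $\epsilon,C>0$, uniform on a $C^\infty$-neighborhood of $\bar f$, with this property. If the images of a set under $\bar f^t$, $0\le t\le n$, have diameter at most $\epsilon$, then the set is covered by the images of at most $Ce^{\kappa n/2}$ maps $\beta\colon[0,1]^{\dim Z}\to Z$ for which all the $\bar f^t\circ\beta$ are $C$-Lipschitz. Hence it contains at most $C'e^{\kappa n/2}\sigma^{-d}$ points with $\sigma$-separated orbits.

In each fiber of $\xi$, choose a bounded number of hyperplanes cutting the unit sphere into pieces of diameter less than $\epsilon/2$. Pulling them back along an orbit of length $l$, we obtain $O(l)$ hyperplanes in the initial fiber. They cut it into a number of pieces that is polynomial in $l$, hence less than $e^{\kappa l/2}$ for a suitable fixed $l$. By uniform continuity, there is $\epsilon_1$ such that, for all metrics near $g$, the part of $Z$ over a set of diameter $2\epsilon_1$ is covered by $e^{\kappa l/2}$ sets whose images up to time $l$ have diameter at most $\epsilon$. Applying this on consecutive intervals of length $l$ gives (ii).

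For (i), the definition of entropy provides some $l'$ and a cover by $e^{(\htop(g)+\kappa)l'}$ sets whose images up to time $l'$ have diameter less than $\epsilon_1/2$. These diameters remain below $\epsilon_1$ for nearby metrics, and we again use consecutive intervals.
\end{proof}

\subsection{Controlling a geodesic and one Jacobi field}

For $v\in C^\infty(M)$, set
\[
\dot f_g[v](y)=\frac{d}{d\epsilon}\Big|_{\epsilon=0}f_{e^{2\epsilon v}g}(y)\in T_{f(y)}Y.
\]
This vector depends linearly on the $2$-jet of $v$ along the unit-speed geodesic $\gamma\colon[0,1]\to M$ underlying $y$, and it is $O(\|v\|_{C^2})$. Fix $\iota\in(0,\frac1{10})$, small compared with the convexity radius. The number $\iota$ and the constants in the next lemma are locally uniform in $g$.

\begin{lem}\label{l:control}
Let $|t_0-\frac12|\le\iota/2$ and let $\rho>0$ be small. Suppose that $\gamma(t)\notin B(\gamma(t_0),\rho)$ whenever $|t-\frac12|\ge\iota$. Then the map $v\mapsto\dot f_g[v](y)$, restricted to functions supported in $B(\gamma(t_0),\rho/2)$, is onto $T_{f(y)}Y$. It has a linear right inverse of norm at most $\rho^{-C}$ with respect to the $C^3$-norm.
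\end{lem}

\begin{proof}
In Fermi coordinates $(t,x)$ along $\gamma$, consider the functions
\[
v=v_0(t)+\langle v_1(t),x\rangle+\tfrac12\langle S(t)x,x\rangle,
\]
cut off at $|x|=\rho/10$, with coefficients supported in $|t-t_0|\le\rho/10$. The geodesic equation of $e^{2\epsilon v}g$ is
\[
\nabla_t\dot\gamma=\epsilon\big(|\dot\gamma|^2\nabla v-2\,dv(\dot\gamma)\dot\gamma\big).
\]
Thus the variation $W$ of $\gamma$ has zero initial data and satisfies $W''+RW=v_1-v_0'\dot\gamma$, where $R$ is the curvature operator. The projection of $\dot f_g[v](y)$ to $TX$ is described by the tangential part of $W(1)$, which is $-\int v_0$, and by the normal parts of $W(1)$ and $W'(1)$.

For normal fields, the equation $W''+RW=U$ with zero initial data can be given any final data by a force $U$ supported in a prescribed interval of length $\rho/20$. Indeed, one takes for $W$ the Jacobi field with these final data, multiplied by a function that rises from $0$ to $1$ on the interval. This costs a power of $\rho^{-1}$. Hence $v_0$ and $v_1$ can be chosen to realize any vector of $TX$.

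It remains to realize the kernel of $TY\to TX$, using $v_0=v_1=0$. In this case $\gamma$ is unchanged. Let $J$ be the Jacobi field given by $y$, where we may assume $r(y)=0$. Its variation $W$ satisfies $W''+RW=SJ$. Since $|J|+|J'|$ is bounded away from $0$ and $\infty$, we have $|J|\ge c\rho$ on one of the two intervals $\rho/20\le|t-t_0|\le\rho/10$. For $U$ supported there, the symmetric matrix
\[
S=|J|^{-2}(UJ^{T}+JU^{T})-|J|^{-4}\langle U,J\rangle JJ^{T}
\]
satisfies $SJ=U$, and the previous paragraph applies.
\end{proof}

\subsection{The random conformal factor}\label{ss:random}

For $j\ge1$, put
\[
m_j=(1.05)^j,\qquad a_j=e^{-m_j},\qquad\varrho_j=e^{-\sqrt{m_j}}.
\]
We call $j$ the \emph{scale}, and drop the index when it is clear. Note that $a_{j+1}=a_j^{1.05}$.

Embed $M$ in a Euclidean space. Choose a partition of unity on $M$, subordinate to a cover by balls of radius $\varrho_j$ with uniformly bounded overlap, whose members have $C^l$-norms $O(\varrho_j^{-l})$ for each $l$. Let $\psi_{j,i}$ be the products of its members with the monomials of degree at most two in the ambient coordinates. There are $e^{O(\sqrt m)}$ such products. For a vector of coefficients $\alpha$, write $\psi_j(\alpha)=\sum_i\alpha_i\psi_{j,i}$. By patching Taylor polynomials, we obtain a linear map $v\mapsto\alpha(v)$ such that
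\begin{equation}\label{e:approx}
|\alpha(v)|\le e^{O(\sqrt m)}\|v\|_{C^3},\qquad\|v-\psi_j(\alpha(v))\|_{C^2}\le C\varrho_j\|v\|_{C^3},
\end{equation}
and $\psi_j(\alpha(v))$ is supported within $\varrho_j$ of the support of $v$.

Let $G_1,G_2,\dots$ be independent standard Gaussian vectors of coefficients, and set
\[
u_j=a_j\psi_j(G_j),\qquad u=\sum_{j\ge1}u_j.
\]
By the Borel--Cantelli lemma, almost surely all entries of $G_j$ are at most $m_j$ in absolute value for large $j$. We always assume this. Then $\|u_j\|_{C^l}\le a_je^{O(\sqrt{m_j})}$ for each $l$, and the series converges in $C^\infty(M)$. We define $\PP$ to be the law of $u$. By independence, $\PP$ gives positive mass to every neighborhood of $0$.

Fix a family $(g_\omega)_{\omega\in[0,1]^k}$. At each scale we need a metric close to $g=e^{2u}g_\omega$ that is independent of $G_j$. Fix a dense sequence in $C^\infty(M)$, and let $\tilde u_j$ be its first member with $\|u-u_j-\tilde u_j\|_{C^{j+5}}\le a_j^2$. Then $\tilde u_j$ takes countably many values and is independent of $G_j$. Fix also an $a_j^2$-dense set $\Omega_j\subset[0,1]^k$ with $O(a_j^{-2k})$ points. The \emph{reference metrics} at scale $j$ are the metrics $e^{2\tilde u_j}g_{\tilde\omega}$ with $\tilde\omega\in\Omega_j$.

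Given $\omega$, let $\tilde g=\tilde g_j$ be a reference metric with $|\tilde\omega-\omega|\le a_j^2$. Then $\tilde g_j\to g$ in $C^\infty$ and $\|g-e^{2u_j}\tilde g\|_{C^5}=O(a^2)$. Consequently
\begin{equation}\label{e:expansion}
\|F_g-F_{\tilde g}\|_{C^1}\le ae^{O(\sqrt m)},\qquad
\big\|f_g-f_{\tilde g}-\dot f_{\tilde g}[u_j]\big\|_{C^0}\le a^2e^{O(\sqrt m)}.
\end{equation}

\section{Equality of the entropies}\label{s:equality}

In this section we assume Theorem~\ref{D}.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $g$ have the property in Theorem~\ref{D}. By \eqref{e:GGM}, we must show that $\hhyp(g)\ge\htop(g)$, and we may assume $\htop(g)>0$. Let $\frac9{10}\htop(g)<h_0<\htop(g)$. By the variational principle, the time-one map has ergodic measures with entropy greater than $h_0$. Among them, choose $\nu$ with $d_+(\nu)$ maximal. Theorem~\ref{D} forces $d_+(\nu)=\dim M-1$.

The average $\int_0^1(\phi_t)_*\nu\,dt$ is ergodic for the flow, has entropy $h_\nu$, and has exactly one zero exponent. By a theorem of Lian and Young \cite[Theorem D$'$]{LY}, in the form used in \cite[Section 5]{GGM}, the entropy of such a measure is approximated by the entropies of horseshoes. Hence $\hhyp(g)>h_0$.
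\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
The function $\htop$ is upper semicontinuous in the $C^\infty$-topology \cite{Yom,New}. The function $\hhyp$ is lower semicontinuous, since a horseshoe persists up to a time change close to the identity \cite{FH}. Hence the sets $\{\htop-\hhyp<1/i\}$ are open, and so are the sets of families contained in them. This gives the $G_\delta$ property. Density follows from Theorem~\ref{A}, because $u$ can be taken arbitrarily small. The two semicontinuity statements and \eqref{e:GGM} give continuity at the points of $\HH$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
For a horseshoe, the logarithm of the number of closed orbits of period at most $T$, divided by $T$, tends to its entropy \cite{Bow}. Each closed geodesic accounts for two closed orbits, so the inequality follows. Under either topological assumption, every metric has $\htop>0$; see \cite[Chapter 5]{Pat}. The open set $\{\hhyp>0\}$ then contains the dense set $\HH$.
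\end{proof}

\section{Transport of unstable discs}\label{s:blocks}

The rest of the paper proves Theorem~\ref{D}. Except in Lemma~\ref{l:smooth}, the function $u$ and the parameter $\omega$ are fixed, and $g=e^{2u}g_\omega$. All statements about a scale $j$ are meant for $j$ sufficiently large, depending on $u$ and $\omega$.

Put $Q=a^{-\epsilon_0}$, where $\epsilon_0>0$ is a small absolute constant. We write $O^*(t)$ for a quantity bounded by $Q^Ct$, where $C$ is an absolute constant independent of $\epsilon_0$. Fixed constants, powers of $m$ and factors $e^{O(\sqrt m)}$ are all at most $Q$. Only finitely many exponents $C$ occur, and we choose $\epsilon_0$ so that each $Q^C$ is at most $a^{-0.001}$.

\subsection{Blocks}

A \emph{frame} of length $n\le m^2$ consists of $d\times d$ matrices $A_0,\dots,A_{n-1}$ and splittings
\[
\R^d=E^s_t\oplus E^c_t\oplus E^u_t,\qquad0\le t\le n,
\]
with projections $P^\bullet_t$, subject to the following conditions. We require that $A_tP^\bullet_t=P^\bullet_{t+1}A_t$, and that $A_t\colon E^\bullet_t\to E^\bullet_{t+1}$ be invertible for $\bullet=c,u$. For $t'\ge t$, set $A^\bullet_{t',t}=A_{t'-1}\cdots A_tP^\bullet_t$. For $t'<t$ and $\bullet=c,u$, define $A^\bullet_{t',t}$ in the same way using the inverses. We further require that
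\begin{gather*}
\|A^s_{t',t}\|\le Q\ \ (t'\ge t),\qquad\|A^u_{t',t}\|\le Q\ \ (t'\le t),\qquad\|A^c_{t',t}\|\le Q\ \ (\text{all }t,t'),\\
\|A^s_{n,0}\|\le a,\qquad\|A^u_{0,n}\|\le a.
\end{gather*}
The superscript $cs$ denotes the sum of the central and stable objects.

A \emph{block} is an orbit $y_0,\dots,y_n\in Y$ of $f_g$, together with a frame in which $A_t=DF_g(y_t)$. An \emph{approximate block} for $F\in\{F_g,F_{\tilde g}\}$ is a sequence $z_0,\dots,z_n\in Y$, together with a frame, such that the errors $e_t=F(z_t)-z_{t+1}$ and the matrices satisfy
\[
|e_t|\le Qa,\qquad\|DF(z_t)-A_t\|\le2a^{0.9}.
\]

Given an approximate block, put $\RR_t(\zeta)=F(z_t+\zeta)-F(z_t)-A_t\zeta$. On a small ball of radius $\varsigma$, this map has Lipschitz constant $O^*(a^{0.9}+\varsigma)$. A sequence $z_t+\zeta_t$ is an orbit of $F$ if and only if
\begin{equation}\label{e:LP}
\begin{split}
\zeta_t={}&A^{cs}_{t,0}\zeta_0+A^u_{t,n}\zeta_n\\
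&+\sum_{i<t}A^{cs}_{t,i+1}\big(e_i+\RR_i(\zeta_i)\big)-\sum_{t\le i<n}A^u_{t,i+1}\big(e_i+\RR_i(\zeta_i)\big).
\end{split}
\end{equation}
If $\zeta_0$ and $\zeta_n$ in the first line are replaced by given vectors of $E^{cs}_0$ and $E^u_n$, the solutions are the orbits with these values of $P^{cs}_0\zeta_0$ and $P^u_n\zeta_n$. We write $\|\zeta\|=\max_t|\zeta_t|$.

\begin{lem}\label{l:shadow}
Let $(z_t)$ be an approximate block for $F$.
\begin{enumerate}
\item[(i)] There is an orbit $z_t+\zeta_t$ of $F$ with $\|\zeta\|=O^*(a)$.
\item[(ii)] If an orbit satisfies $\|\zeta\|\le a^{0.05}$ and $\zeta_0,\zeta_n=O^*(a^{0.9})$, then
\[
P^c_n\zeta_n=A^c_{n,0}\zeta_0+\sum_{i<n}A^c_{n,i+1}e_i+O^*(a^{1.8}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Without the two boundary terms, the right side of \eqref{e:LP} is a contraction of the ball $\|\zeta\|\le a^{0.9}$, with values $O^*(a)$. This gives (i). In (ii), equation \eqref{e:LP} gives $\|\zeta\|\le O^*(a^{0.9})+O^*(a^{0.05})\|\zeta\|$. Hence $\|\zeta\|=O^*(a^{0.9})$ and $\RR_i(\zeta_i)=O^*(a^{1.8})$. Now take the central part of \eqref{e:LP} at $t=n$.
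\end{proof}

\subsection{Discs}

A \emph{disc} at a point $y\in Y$ equipped with a splitting is a set
\[
D=\{y+\beta+\varphi(\beta):\beta\in E^u,\ |\beta|\le R\},
\]
where $\varphi$ is a $C^1$ map into $E^{cs}$. Its \emph{radius} is $R$, its \emph{slope} is $\sup\|d\varphi\|$, its \emph{offset} is $\varphi(0)$, and its \emph{central offset} is $P^c\varphi(0)$. We call $D$ \emph{$a$-flat} if
\[
R\ge a^{0.9},\qquad\sup\|d\varphi\|\le a^{0.6},\qquad|\varphi(0)|\le a^{0.9},
\]
and \emph{$a$-centered} if, in addition, $|P^c\varphi(0)|\le a^{1.2}$.

We will often \emph{rebase} a disc. Suppose that its radius, slope and offset are at most $1$ and that the projections are $O^*(1)$. Move the point and the projections by at most $\varepsilon$, where $\varepsilon\le a^{0.01}R$. On $D$, the new unstable coordinate is $O^*(\varepsilon)$-close to $\beta$ in $C^1$. So $D$ contains a disc at the new point whose radius, slope and offsets differ from the old ones by $O^*(\varepsilon)$.

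\begin{lem}\label{l:transport}
Let $(z_t)$ be an approximate block for $F=F_g$. Let $y_0$ and $y_n$ be points with splittings, $O^*(a)$-close to $z_0$ and $z_n$ with their splittings. Let $D$ be an $a$-flat disc at $y_0$ with central offset $c$, where $|c|\le a$. Then $F^n$ maps a compact part $D_0$ of $D$ diffeomorphically onto a disc $D'$ at $y_n$, with the following properties.
\begin{enumerate}
\item[(i)] $D'$ has radius $a^{0.85}$, slope at most $a^{0.7}$, and offset of norm at most $a^{0.95}$.
\item[(ii)] The orbits from $D_0$ stay within $a^{0.8}$ of $(z_t)$, and $F^n$ expands the vectors tangent to $D_0$ by a factor of at least $a^{-1/2}$.
\item[(iii)] For $y\in D_0$, the vector $y-y_0$ is $O^*(a^{0.9})$, and its central component in the splitting at $y_0$ is $c+O^*(a^{1.6})$.
\end{enumerate}
\end{lem}

\begin{proof}
Rebase $D$ at $z_0$. We obtain the graph of a map $\varphi$ over the ball of radius $\frac12a^{0.9}$, with
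\[
\|d\varphi\|\le2a^{0.6},\qquad|\varphi(0)|\le2a^{0.9},\qquad P^c_0\varphi(0)=O^*(a).
\]
For $\beta\in E^u_n$ with $|\beta|\le2a^{0.85}$, replace the boundary terms in \eqref{e:LP} by $A^{cs}_{t,0}\varphi(P^u_0\zeta_0)+A^u_{t,n}\beta$. Consider the resulting map on the closed convex set
\[
\|\zeta\|\le a^{0.8},\qquad|P^u_0\zeta_0|\le\tfrac12a^{0.9}.
\]
Its values are $O^*(a^{0.85})$, their unstable parts at $t=0$ are $O^*(a)$, and its Lipschitz constant is $O^*(a^{0.6})$. It therefore has a unique fixed point, which is $C^1$ in $\beta$, with $\partial_\beta\zeta=O^*(1)$.

Differentiating the equation, we obtain in turn that $\partial_\beta P^u_0\zeta_0$, $\partial_\beta\zeta_0$ and $\partial_\beta P^{cs}_n\zeta_n$ are $O^*(a^{0.8})$. Since $P^u_0\zeta_0=O^*(a)$, we have $P^c_0\zeta_0=O^*(a)$, and the equation gives $P^{cs}_n\zeta_n=O^*(a)$. The points $z_n+\zeta_n$ thus form a disc at $z_n$ of radius $2a^{0.85}$, slope $O^*(a^{0.8})$ and offset $O^*(a)$. Rebasing it at $y_n$ yields $D'$, together with (i) and (ii).

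The unstable component of $y-y_0$ is $O^*(a)$ in the splitting at $y_0$ as well. As $D$ has slope at most $a^{0.6}$, assertion (iii) follows.
\end{proof}

Following a block, we can always pass from one scale to the next coarser one.

\begin{lem}\label{l:plain}
Let $(y_t)$ be a block at scale $j$, and let $D$ be an $a_j$-centered disc at $y_0$. Then its transport $D'$ along $(y_t)$ is $a_{j-1}$-centered, and each of the four defining inequalities holds with a factor of two to spare.
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:shadow}(ii), with $e_i=0$, to the orbit that ends at the point of $D'$ over $\beta=0$. By Lemma~\ref{l:transport}(iii), the central offset of $D'$ is $A^c_{n,0}c+O^*(a^{1.6})$, of norm at most $a^{1.15}$. Since $a=a_{j-1}^{1.05}$, this and Lemma~\ref{l:transport}(i) give the claim.
\end{proof}

\section{Steering in the central directions}\label{s:steering}

To pass to a finer scale, we must reduce the central offset. We do so by following a different orbit segment with nearly the same ends.

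\subsection{Words and their displacements}

Fix a scale $j$, a reference metric $\tilde g$, and $n\le m^2$. A \emph{word} is an orbit $z_0,\dots,z_n$ of $f_{\tilde g}$ with $r(z_0)=0$ and $|r(z_n)|\le Q$, together with a frame such that $\|DF_{\tilde g}(z_t)-A_t\|\le a^{0.9}$. Its \emph{boundary data} are
\[
z_0,\quad z_n,\quad P^\bullet_0,\quad P^\bullet_n,\quad A^c_{n,0}.
\]
Divide the Euclidean space of boundary data into cubes of diameter $a$. The words with data in a given cube form a \emph{cluster}. There are at most $a^{-C}$ non-empty clusters, where $C$ depends only on $d$.

In each non-empty cluster, fix one word and mark its data with a star. Fix also a maximal family $\WW$ of words of the cluster whose projections to $Z$ are $a^{0.1}$-separated. This family is finite. All these choices depend on $j$, $\tilde g$ and $n$ only, and not on $G_j$.

Let $V=E^{c*}_n$, and define a map with values in $V$ by
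\[
\Xi(y,y')=P^{c*}_n(y'-z^*_n)-A^{c*}_{n,0}(y-z^*_0).
\]
For $w=(z_t)\in\WW$, define a linear map $L_w$ and the \emph{displacement} $b_w\in V$ by
\[
L_w\alpha=P^{c*}_n\sum_{i<n}A^c_{n,i+1}\,\dot f_{\tilde g}[\psi_j(\alpha)](z_i),\qquad
b_w=\Xi(z_0,z_n)+aL_wG_j.
\]
When $\tilde g$ is the reference metric attached to $g$, we have $b_w=O^*(a)$, and $w$ is an approximate block for $F_g$ by \eqref{e:expansion}.

\begin{lem}\label{l:displacement}
If an orbit $(y_t)$ of $F_g$ stays within $a^{0.05}$ of $w\in\WW$, and is within $O^*(a^{0.9})$ of it at both ends, then $\Xi(y_0,y_n)=b_w+O^*(a^{1.8})$.
\end{lem}

\begin{proof}
By \eqref{e:expansion}, $e_i=\dot f_{\tilde g}[u_j](z_i)+O^*(a^2)$. Insert this in Lemma~\ref{l:shadow}(ii). Replace $P^c_n$ and $A^c_{n,0}$ by the starred matrices, at a cost of $O^*(a^{1.9})$, and apply $P^{c*}_n$.
\end{proof}

\subsection{The distribution of displacements}

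We call a pair $(w,w')\in\WW^2$ \emph{free} if $L_w-L_{w'}$ has a right inverse $V\to\{\alpha\}$ of norm at most $a^{-0.01}$, and \emph{tied} otherwise. Define $\Delta\ge1$ by
\[
\Delta^2=1+\#\{\text{tied pairs}\}+(\#\WW)^2\exp(-\tfrac12a^{-0.08}).
\]
Fix a smooth radial function $\theta\ge0$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. With $\eta=a^{1.5}$, consider the counting function
\[
\Phi(v)=\sum_{w\in\WW}\theta\Big(\frac{v-b_w}{\eta}\Big),\qquad v\in V.
\]
Write $\Phi=\Phi_{\mathrm{low}}+\Phi_{\mathrm{high}}$, where the Fourier transforms of the two terms are the restrictions of $\hat\Phi$ to $|p|\le a^{-1.05}$ and to $|p|>a^{-1.05}$.

The next lemma is the only further probabilistic input.

\begin{lem}\label{l:smooth}
There is $C_0=C_0(d,k)$ such that, almost surely, for all large $j$,
\[
\|\Phi_{\mathrm{high}}\|_\infty\le a^{-C_0}\Delta
\]
for every reference metric at scale $j$, every $n\le m^2$, and every cluster.
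\end{lem}

\begin{proof}
Condition on $\tilde u_j$. Then $\WW$, $L_w$ and $\Delta$ are fixed, while $G_j$ is still a standard Gaussian vector. We have
\begin{equation}\label{e:fourier}
\hat\Phi(p)=\eta^{\dim V}\hat\theta(\eta p)\,\Sigma(p),\qquad\Sigma(p)=\sum_{w\in\WW}e^{-i\langle p,b_w\rangle}.
\end{equation}
For a free pair, $|(L_w-L_{w'})^Tp|\ge a^{0.01}|p|$. If $|p|>a^{-1.05}$, it follows that
\[
\big|\mathbb E\,e^{-i\langle p,b_w-b_{w'}\rangle}\big|=\exp\big(-\tfrac12a^2|(L_w-L_{w'})^Tp|^2\big)\le\exp(-\tfrac12a^{-0.08}).
\]
Hence $\mathbb E|\Sigma(p)|^2\le\Delta^2$ for these $p$, and Fourier inversion gives $\mathbb E\|\Phi_{\mathrm{high}}\|_\infty\le\|\hat\theta\|_1\Delta$.

The number of choices of a reference metric, a length and a cluster is at most $a^{-C}$, with $C=C(d,k)$. Put $C_0=C+1$. By Markov's inequality, the estimate fails at scale $j$ with probability $O(a_j)$. This is summable in $j$.
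\end{proof}

From now on, $u$ satisfies the conclusion of Lemma~\ref{l:smooth}, and $\omega$ is arbitrary. We put $h=\htop(g)$. We may assume $h>0$, since otherwise Theorem~\ref{D} is vacuous for $g$.

\subsection{Few pairs are tied}

\begin{lem}\label{l:tied}
If $m\le n\le m^2$, then in each cluster
\[
\#\WW\le a^{-d}e^{1.01hn},\qquad\#\{\text{tied pairs}\}\le a^{-d}e^{1.61hn}.
\]
\end{lem}

\begin{proof}
We use Lemma~\ref{l:count} with $\kappa=h/1000$. It applies to $\tilde g_j$, since $\tilde g_j\to g$, and it gives the first bound at once. For the second, put
\[
\ell=\lceil m^{1/4}\rceil,\qquad\vartheta=e^{-m^{1/3}},\qquad\rho=\vartheta^2.
\]
For every fixed $C$, the quantities $(\log n)/\ell$, $n\vartheta$, $\vartheta e^{C\ell}$ and $\varrho_j\rho^{-C}$ tend to zero.

Let $(w_1,w_2)$ be a pair of words. Let $x_1,x_2\colon\R\to X$ be the underlying orbits of the flow of $\tilde g$, and let $\gamma_1,\gamma_2$ be the geodesics. For $\nu\in\{1,2\}$ and an integer $0\le i<n$, call $t$ a \emph{test time} if $|t-i-\frac12|\le\iota/2$. The \emph{other times} are all $(\nu',t')\in\{1,2\}\times[0,n]$, except those with $\nu'=\nu$ and $|t'-i-\frac12|<\iota$.

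\smallskip
\emph{Step 1. Suppose that, for some $(\nu,i)$ and some test time $t$, the ball $B=B(\gamma_\nu(t),\rho)$ is not visited at any of the other times. Then the pair is free.}

Let $(z_t)=w_\nu$. Combining Lemma~\ref{l:control} with \eqref{e:approx}, we obtain an approximate right inverse of the map
\[
\alpha\mapsto\dot f_{\tilde g}[\psi_j(\alpha)](z_i)\in T_{z_{i+1}}Y,
\]
restricted to the $\alpha$ for which $\psi_j(\alpha)$ is supported in $B$. Its error is $O(\varrho_j\rho^{-C})=o(1)$. So this map has an exact right inverse of norm $e^{O(\sqrt m)}$.

Given $v\in V$, apply this inverse to the vector $DF_{\tilde g}(z_i)A^c_{i,n}v\in T_{z_{i+1}}Y$. We get $\alpha=O^*(|v|)$. Only one of the $2n$ terms in $L_{w_1}\alpha-L_{w_2}\alpha$ is non-zero. Up to sign, it equals
\[
P^{c*}_nA^c_{n,i+1}DF_{\tilde g}(z_i)A^c_{i,n}v=v+O^*(a^{0.9}|v|).
\]
Thus $L_{w_1}-L_{w_2}$ has a right inverse of norm $O^*(1)\le a^{-0.01}$.

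\smallskip
\emph{Step 2. If the pair is tied, then for every $(\nu,i)$ there are a test time $t$, one of the other times $(\nu',t')$, and a sign such that}
\begin{equation}\label{e:coincidence}
\operatorname{dist}\big(x_\nu(t),\pm x_{\nu'}(t')\big)<\vartheta.
\end{equation}

Suppose not. Cover the other times by $O(n)$ intervals of length at most $\iota$. Suppose that $t_1,t_2$ are test times with $|t_1-t_2|\ge10\rho$, and that $\gamma_\nu(t_1)$ and $\gamma_\nu(t_2)$ are within $\rho$ of the arc given by one such interval. Then the directions of the two short geodesics agree up to sign within $O(\rho/|t_1-t_2|)$. Since \eqref{e:coincidence} fails, $|t_1-t_2|=O(\rho/\vartheta)=O(\vartheta)$. The test times that violate the hypothesis of Step~1 therefore have total measure $O(n\vartheta)=o(1)$. So the pair is free, a contradiction.

\smallskip
\emph{Step 3. In a tied pair, one fifth of the total length is a copy of parts of the rest.}

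The \emph{windows} are the intervals $\{\nu\}\times[q\ell,(q+1)\ell]$, $q\in\mathbb Z$, that meet $\{\nu\}\times[-5\ell,n+5\ell]$. A window is \emph{inner} if its times lie in $[0,n]$. Let $I$ be an inner window, and apply Step~2 with $i=q\ell$. By Gronwall's inequality,
\begin{equation}\label{e:copy}
\operatorname{dist}\big(x_\nu(t+s),\pm x_{\nu'}(t'\pm s)\big)\le\vartheta e^{C\ell},\qquad|s|\le5\ell.
\end{equation}
Hence the orbit on $I$ is $o(1)$-close to a translated, and possibly reversed, copy of the orbit on an interval $I'$ of length $\ell$.

We can arrange that $I'\cap I=\varnothing$. This is automatic unless $\nu'=\nu$ and $|t-t'|\le2\ell$. In that case the sign is $+$, since otherwise \eqref{e:copy} with $s=(t'-t)/2$ would make a point of $X$ close to its opposite. As $|t-t'|\ge\iota/2$, we may iterate \eqref{e:copy} $O(\ell)$ times and replace the shift $t'-t$ by a multiple whose absolute value lies in $(2\ell,4\ell]$.

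Now $I'$ is covered by two windows different from $I$. Join $I$ to both. Every subgraph of the resulting graph has at most twice as many edges as vertices, and so has a vertex of degree at most four. The graph is therefore $5$-colorable. Hence there is a set $\mathcal S$, consisting of at least one fifth of the inner windows, such that for each $I\in\mathcal S$ the interval $I'$ is covered by windows outside $\mathcal S$.

\smallskip
\emph{Step 4. The count.}

For a tied pair, record the set $\mathcal S$. For each $I\in\mathcal S$, record the sign, the index $\nu'$, and the position of $I'$ up to $1/n$. These data take $n^{O(n/\ell)}=e^{o(n)}$ values. There are at most $1.6\,n/\ell+O(1)$ windows outside $\mathcal S$. For each of them, record a set of the cover in Lemma~\ref{l:count}(i), for time $\ell$, that contains its initial point. In all there are at most $e^{1.6(h+\kappa)n+o(n)}$ records.

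Two pairs with the same record stay within $\epsilon_1+o(1)$ of each other in $X$ on $[0,n]$. By Lemma~\ref{l:count}(ii), each record comes from at most $(Ce^{\kappa n}a^{-0.1d})^2$ pairs. The second bound follows.
\end{proof}

\subsection{Rich blocks}

Put $\Theta=2a^{-C_0}\Delta$. We call a word $w\in\WW$ \emph{rich} if $\Phi(b_w)\ge3\Theta/a$, and \emph{poor} otherwise.

A cube of diameter $\eta$ in $V$ contains the displacements of at most $3\Theta/a$ poor words, and all displacements lie in the unit ball. By Lemma~\ref{l:tied}, for $m\le n\le m^2$ the number of poor words of length $n$, in all clusters together, is at most $a^{-C_1}e^{0.81hn}$, where $C_1=C_1(d,k)$. Let $K\ge\max\{1,100C_1/h\}$ be a constant, and put
\[
n_j=\lceil Km_j\rceil.
\]
Then
\begin{equation}\label{e:poor}
\#\{\text{poor words of length $n_j$ at scale $j$}\}\le e^{0.85hn_j}.
\end{equation}

Let $(y_t)$ be a block of length $n=n_j$ at scale $j$, translated so that $r(y_0)=0$. It is an approximate block for $F_{\tilde g}$, and by Lemma~\ref{l:shadow}(i) it is $O^*(a)$-close to an orbit of $F_{\tilde g}$. Project the initial point of this orbit to $Y$, and translate the orbit so that it starts at $r=0$. With the frame of $(y_t)$, it is a word. By the maximality of $\WW$ in the cluster of this word, its projection to $Z$ stays within $a^{0.1}$ of that of some $w\in\WW$. The $r$-coordinates then differ by $O(na^{0.1})$.

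Thus $(y_t)$ stays within $a^{0.05}$ of $w$, and its boundary data are $O^*(a)$-close to those of every word of the cluster. We choose such a $w$ and call it the \emph{model} of the block. The block is \emph{rich} if its model is rich.

\begin{lem}\label{l:polynomial}
There is an integer $q$, independent of $j$, with the following property. For each rich block $(y_t)$ of length $n=n_j$, there is a real polynomial $\mathsf p$ on $E^c_n$, of degree at most $q$ and with $\mathsf p(0)=1$, such that the following holds. Let $v\in E^c_n$ satisfy $|v|\le a^{1.1}$ and $|\mathsf p(v)|\ge a$. Then every $a$-flat disc at $y_0$ with central offset $c$, $|c|\le a$, can be transported as in Lemma~\ref{l:transport}, along some word, to a disc at $y_n$ with central offset $A^c_{n,0}c+v+O(a^{1.5})$.
\end{lem}

\begin{proof}
Let $w$ be the model. By \eqref{e:fourier}, the derivatives of $\Phi_{\mathrm{low}}$ of order $q+1$ are $O(a^{-1.05(q+1)}\#\WW)$. Let $\mathsf t$ be the Taylor polynomial of degree $q$ of $\Phi_{\mathrm{low}}(b_w+\cdot\,)$ at $0$. On the ball of radius $2a^{1.1}$, the remainder is $O(a^{0.05(q+1)}\#\WW)$. By Lemma~\ref{l:tied}, $\#\WW$ is at most a fixed power of $a^{-1}$, so we can fix $q$ for which the remainder is at most $1$. By Lemma~\ref{l:smooth},
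\[
|\Phi(b_w+v)-\mathsf t(v)|\le\Theta\qquad\text{for }v\in V,\ |v|\le2a^{1.1}.
\]
Since $w$ is rich, $\mathsf t(0)\ge2\Theta/a$. Set $\mathsf p(v)=\mathsf t(P^{c*}_nv)/\mathsf t(0)$ for $v\in E^c_n$.

For $v$ as in the statement, $P^{c*}_nv=v+O(a^2)$ and $|\mathsf t(P^{c*}_nv)|\ge2\Theta$. Hence $\Phi(b_w+P^{c*}_nv)\ne0$, and there is $w'\in\WW$ with
\[
b_{w'}-b_w=v+O(a^{1.5}).
\]
Transport the disc along $w'$. Let $(y'_t)$ be the orbit that ends at the point of the new disc over $\beta=0$. Apply Lemma~\ref{l:displacement} to $(y'_t)$ and $w'$, and to $(y_t)$ and $w$. Subtracting, and replacing the starred matrices by those of the block, we get
\[
P^c_n(y'_n-y_n)-A^c_{n,0}(y'_0-y_0)=b_{w'}-b_w+O^*(a^{1.8}).
\]
The first term is the new central offset. By Lemma~\ref{l:transport}(iii), $A^c_{n,0}(y'_0-y_0)=A^c_{n,0}c+O^*(a^{1.6})$.
\end{proof}

The displacement that we need might be a zero of $\mathsf p$. Using two blocks avoids this.

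\begin{prop}\label{p:steering}
Suppose that an orbit segment consists of two consecutive rich blocks of length $n_j$ at scale $j$, whose splittings agree at the common point. Then every $a_j$-centered disc at its initial point can be transported, by two applications of Lemma~\ref{l:transport}, to an $a_{j+1}$-centered disc at its final point.
\end{prop}

\begin{proof}
Let $B_1,B_2$ be the matrices $A^c_{n,0}$ of the two blocks, let $\mathsf p_1,\mathsf p_2$ be their polynomials, and let $c$ be the central offset of the disc. On the ball of radius $a^{1.15}$ in the central space at the common point, consider the polynomials
\[
c'\mapsto\mathsf p_1(c'-B_1c),\qquad c'\mapsto\mathsf p_2(-B_2c').
\]
Each takes the value $1$ on this ball, because $|B_1c|\le Qa^{1.2}\le a^{1.15}$.

The pairs of polynomials of degree at most $q$ with supremum norm $1$ on a ball form a compact set, and the product of two such polynomials is not zero. So there is a point $c'$ of the ball at which both of our polynomials exceed, in absolute value, a positive constant depending only on $q$ and $d$. This constant is greater than $a$.

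Apply Lemma~\ref{l:polynomial} to the first block with $v=c'-B_1c$. The result is an $a$-flat disc with central offset $c'+O(a^{1.5})$. Apply the lemma to the second block with $v=-B_2c'$. Both vectors $v$ have norm at most $a^{1.1}$. The final central offset is $O^*(a^{1.5})\le a_{j+1}^{1.2}$, and the final disc is $a_{j+1}$-flat by Lemma~\ref{l:transport}(i).
\end{proof}

\section{Creating a Lyapunov exponent}\label{s:exponent}

Let $\mu$ be as in Theorem~\ref{D}, so that $h_\mu>0.9h$. Since $d_+(\mu)<\dim M-1$, the Oseledets space of exponent zero in $\xi$ is non-trivial. There is an ergodic measure $\hat\mu$ of $\bar f$ that projects to $\mu$ and is carried by the unit spheres of these spaces; see \cite[Chapter 6]{Via}. For this measure $\chi=0$. By Lemma~\ref{l:exponents}, it has exactly $2d_+(\mu)$ positive exponents on $TY$.

At $\hat\mu$-almost every point, and at its translates in $Y$, we use the splitting of $\R^d$ according to the signs of the exponents, with the normal space of $Y$ included in $E^s$.

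\subsection{Typical blocks are rich}

We recall two standard facts. The first is the tempered form of the Oseledets theorem \cite{BP}. There is $\lambda>0$ such that, along almost every orbit and for every $\epsilon>0$,
\[
\|A^c_{t',t}\|\le C_\epsilon e^{\epsilon(|t|+|t'|)},\qquad
\|A^\bullet_{t',t}\|\le C_\epsilon e^{\epsilon(|t|+|t'|)-\lambda|t'-t|}.
\]
Here $\bullet=s$ for $t'\ge t$, and $\bullet=u$ for $t'\le t$. We fix the constant $K$ of Section~\ref{s:steering} so that, in addition, $K\lambda\ge2$. On a set of measure close to one, each $C_\epsilon$ is bounded. The points $y$ of this set have the following property, with a threshold on $j$ that is independent of $y$.
\begin{itemize}
\item[($*$)] For each $B$ and all large $j$, every segment of the orbit of $y$ that has length at least $Km_j$ and times in $[-Bm_j,Bm_j]$ is a block at scale $j$.
\end{itemize}

The second fact is the Brin--Katok formula \cite{BK}. Let $B_t(x,\epsilon)\subset X$ be the closed Bowen ball of $\phi_1$. Given $\delta'>0$, every set of positive $\mu$-measure has a subset of positive measure on which, for some $\epsilon>0$ and all $t$ beyond a fixed time,
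\begin{equation}\label{e:BK}
e^{-(h_\mu+\delta')t}\le\mu(B_t(x,\epsilon))\le\mu(B_t(x,4\epsilon))\le e^{-(h_\mu-\delta')t}.
\end{equation}

Put $T_j=2\sum_{i<j}n_i$. Since $\sum_{i<j}m_i\le20m_j$, we have $T_{j+1}\le50n_j$ for large $j$.

\begin{lem}\label{l:typical}
There are a set $\Gamma_0\subset Z$ of positive $\hat\mu$-measure, on which $(*)$ holds uniformly, and an integer $j_1$ with the following property. For all $y\in\Gamma_0$ and $j\ge j_1$, the orbit of $y$ on $[T_j,T_{j+1}]$ consists of two rich blocks at scale $j$.
\end{lem}

\begin{proof}
By $(*)$, the two halves of this segment are blocks. Let $n=n_j$. Let $\mathcal P_j\subset X$ be the set of points whose first $n$ iterates stay within $Ca^{0.05}$ of the projection of a poor word of length $n$, where $C$ is a Lipschitz constant of $Y\to X$. A block whose initial point projects outside $\mathcal P_j$ is rich. By \eqref{e:poor}, $\mathcal P_j$ is covered by $e^{0.85hn}$ sets whose Bowen diameter for time $n$ is $o(1)$.

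Let $X_0$ be a set of positive measure on which \eqref{e:BK} holds with $\delta'=10^{-4}h$. Let $T$ be $T_j$ or $T_j+n$. By the lower bound in \eqref{e:BK}, $X_0$ is covered by $e^{(h_\mu+\delta')T}$ sets whose Bowen diameter for time $T$ is at most $4\epsilon$. The upper bound, for time $T+n$, then gives
\[
\mu(X_0\cap\phi_{-T}\mathcal P_j)\le e^{(h_\mu+\delta')T}\,e^{0.85hn}\,e^{-(h_\mu-\delta')(T+n)}\le e^{-0.03hn}.
\]
This is summable in $j$. So almost every point of $X_0$ lies in only finitely many of these sets, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{D}}

Fix $\delta>0$. We construct a measure $\nu$ with $h_\nu>h_\mu-4\delta$ and $d_+(\nu)>d_+(\mu)$, which suffices.

Choose $j_0\ge j_1$ so large that the results of Sections~\ref{s:blocks} and~\ref{s:steering}, and $(*)$ with $B=100K$, hold at all scales $j\ge j_0$. Choose $\varepsilon>0$ so small that a disc which is $a_{j_0}$-centered with a factor of two to spare is still $a_{j_0}$-centered after rebasing by $\varepsilon$.

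Let $\Gamma\subset\bar f^{\,T_{j_0}}(\Gamma_0)$ be a set of positive measure with the following properties:
\begin{itemize}
\item its points and their projections $P^\bullet$ are within $\varepsilon/2$ of one another;
\item $r(f^Ny)-r(y)=o(N)$ uniformly on $\Gamma$;
\item \eqref{e:BK} holds on the projection of $\Gamma$ to $X$, with $\delta'=\delta$ and some $\epsilon>0$.
\end{itemize}
Cover $X$ by $L$ sets of diameter less than $\epsilon$, and choose $\sigma\in(0,\frac12)$ with $\sigma\log L<\delta$.

\smallskip
\emph{Step 1. Transport along one return.}
Let $N$ be large, and let $j_*$ be the largest integer with $100Km_{j_*}\le\sigma N$. Then $m_{j_*}\ge2\lambda'N$, where $\lambda'=\sigma/(210K)$ is independent of $N$.

Let $y\in\Gamma\cap\bar f^{-N}\Gamma$, regarded as a point of $Y$ with $r(y)=0$. Cut its orbit on $[0,N]$ into the following consecutive pieces:
\begin{itemize}
\item two segments of length $n_j$ for each $j=j_0,\dots,j_*-1$;
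\item one middle segment;
\item one segment of length $n_j$ for each $j=j_*-1,\dots,j_0+1$.
\end{itemize}
The first and last groups have total length at most $\sigma N$.

The segments of the first group are rich blocks, by Lemma~\ref{l:typical}. The middle segment is a block at scale $j_*$ for large $N$, by $(*)$ with $B=200K/\sigma$. The segment of length $n_j$ in the last group is a block at scale $j$, by $(*)$ with $B=100K$ applied to the point $\bar f^{\,N-T_{j_0}}y\in\Gamma_0$.

Start with an $a_{j_0}$-centered disc at $y$. Proposition~\ref{p:steering} carries it through the first group to an $a_{j_*}$-centered disc. Lemma~\ref{l:plain} then carries it along the middle segment and the last group. We arrive at a disc at $f^Ny$ that is $a_{j_0}$-centered with a factor of two to spare.

By Lemma~\ref{l:transport}(ii), $F^N$ maps a compact part of the initial disc onto the final one, and expands its tangent vectors by at least $a_{j_*}^{-1/2}\ge e^{\lambda'N}$. During the middle segment, the corresponding orbits stay within $a_{j_*}^{0.8}$ of the orbit of $y$.

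\smallskip
\emph{Step 2. Choice of the returns.}
By the ergodic theorem, there are arbitrarily large $N$ with $\hat\mu(\Gamma\cap\bar f^{-N}\Gamma)\ge\hat\mu(\Gamma)^2/2$. By \eqref{e:BK}, this intersection contains at least $\frac12\hat\mu(\Gamma)^2e^{(h_\mu-\delta)N}$ points whose orbits in $X$ are $\epsilon$-separated on $[0,N]$.

Sort these points by their itineraries in the chosen cover outside the middle segment, and by the value of $r(f^Ny)$ up to $\varepsilon/4$. There are $O(NL^{\sigma N})$ classes. For large $N$, we obtain a set $\mathcal A\subset\Gamma\cap\bar f^{-N}\Gamma$ and a number $s$ such that:
\begin{itemize}
\item $\#\mathcal A\ge e^{(h_\mu-3\delta)N}$;
\item the orbits of the points of $\mathcal A$ are $\epsilon$-separated in $X$ during the middle segment;
\item $|r(f^Ny)-s|<\varepsilon/2$ for all $y\in\mathcal A$.
\end{itemize}
The last condition is open in $s$, so we may take $s\ne0$. Moreover $s=o(N)$. We fix $N$ so large that
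\begin{equation}\label{e:chi}
0<|\chi_0|<\lambda'/2,\qquad\text{where }\chi_0=s/N,
\end{equation}
and so large that points of $Y$ at distance $a_{j_*}^{0.8}$ project to points of $X$ at distance less than $\epsilon/4$.

\smallskip
\emph{Step 3. Concatenation.}
Let $y^0,y^1,\dots$ be any sequence in $\mathcal A$. The point $f^N(\tau_{is}y^i)$ and its splitting are within $\varepsilon$ of the point $\tau_{(i+1)s}y^{i+1}$ and its splitting. Start with an $a_{j_0}$-centered disc $D^0$ at $y^0$, and alternate Step~1 with rebasing. We obtain $a_{j_0}$-centered discs $D^i$ at the points $\tau_{is}y^i$, such that $F^N$ maps a compact part of $D^i$ onto $D^{i+1}$ as in Step~1. By compactness, some point of $D^1\subset Y$ has a forward orbit that passes through all these parts.

For a constant $B$ independent of the sequence, this point $y$ has the following two properties.
\begin{enumerate}
\item[(a)] $|r(f^ty)-r(f^{t'}y)-(t-t')\chi_0|\le B$ for all $t,t'\ge0$.
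\item[(b)] There is a subspace of $T_yY$ of dimension $2d_+(\mu)$, namely $T_yD^1$, whose vectors satisfy $|Df^tv|\ge B^{-1}e^{\lambda'(t-t')}|Df^{t'}v|$ for all $t\ge t'\ge0$.
\end{enumerate}
Both properties are invariant under the translations in $r$. The set $\mathcal K\subset Z$ of all points that have them is compact and forward invariant.

Sequences that differ in one of the terms $y^1,\dots,y^p$ give orbits that are $\epsilon/2$-separated in $X$ on $[0,pN]$. So the projection of $\mathcal K$ to $X$ has topological entropy at least $h_\mu-3\delta$. By the variational principle, it carries an ergodic measure $\nu$ with $h_\nu>h_\mu-4\delta$. This measure lifts to an ergodic measure $\hat\nu$ on $\mathcal K$.

\smallskip
\emph{Step 4. The exponents of $\nu$.}
Let $\lambda_i$ be the exponents of $\nu$ on $\xi$, and apply Lemma~\ref{l:exponents} to $\hat\nu$. By (a), $\chi=\chi_0$. By (b), at least $2d_+(\mu)$ of the numbers $\lambda_i$ and $\lambda_i-\chi_0$ are at least $\lambda'$. Hence at least $d_+(\mu)$ of the $\lambda_i$ are at least $\lambda'-|\chi_0|$, which exceeds $|\chi_0|$ by \eqref{e:chi}.

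In addition, $\chi_0$ is one of the $\lambda_i$. Since the cocycle on $\xi$ is symplectic, so is $|\chi_0|>0$. Therefore $d_+(\nu)\ge d_+(\mu)+1$. \qed

\end{document}
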